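# Infinitely many solutions of the prescribed scalar curvature equation without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wei and Yan conjectured that $-\Delta u=Ku^{\frac{N+2}{N-2}}$ has infinitely many positive solutions when the maximum set of $K$ is a manifold without boundary of positive dimension. Ji and Pu recently showed that this can fail when $K$ is flat of order $N-2$. We prove it for every smooth $K$ that is flat of exact order $m<N-2$ along a closed submanifold of local maximum points. The submanifold may have any positive dimension, topology and shape, and no symmetry is assumed. The solutions have unbounded energy.

## 1. Introduction

We study

$$-\Delta u=K(y)u^{\frac{N+2}{N-2}},\qquad u>0,\qquad u\in D^{1,2}(\mathbb R^N).\tag{1.1}$$

By stereographic projection this is the problem of prescribing scalar curvature on $\mathbb S^N$.

### Known results

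Wei and Yan [WY] proved that (1.1) has infinitely many solutions if $N\ge5$, $K$ is positive and radial, and

$$K(y)=K_0-c_0\big||y|-r_0\big|^m+O\big(\big||y|-r_0\big|^{m+\theta}\big)\tag{1.2}$$

near $|y|=r_0$, with $r_0,c_0,\theta>0$ and $2\le m<N-2$. They conjectured the same conclusion whenever the maximum set of $K$ is a smooth $l$-dimensional manifold without boundary, $1\le l\le N-1$. The later results closest to ours are the following.

* For radial $K$, further families of solutions were built in [GMPY, DMW].
* Peng, Wang and Wei [PWW] treated $N\ge5$ and $K=K(|y'|,y'')$ with $y'\in\mathbb R^2$, near a stable critical point with negative Laplacian. Saddle points are allowed, but a rotational symmetry remains.
* Leung [Le] expanded the reduced energy of many bubbles of comparable scales near a hypersurface.
* Li, Wei and Yang [LWY] allowed the *remainder* in (1.2) to be non-symmetric. They assume $\theta>2$ and $\min\{\frac{N-2}2,2\}<m<N-2$, in those dimensions $N\geq5$ for which a certain trigonometric series inequality holds. The maximum set is still a round sphere and the leading term is still radial. (We quote this result from [JP].)
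* Ji and Pu [JP] disproved the unrestricted conjecture. For each $N\ge4$ they found $K$ satisfying (1.2) with $m=N-2$ for which (1.1) has only finitely many solutions. They also treat $N=3$, $m=2$.

To our knowledge, the conjecture has remained open for $m<N-2$, even for a nondegenerate maximum along a general closed curve.

### The result

Let $M\subset\mathbb R^N$ be a smooth compact submanifold without boundary, of dimension $1\le l\le N-1$. Put $d(y)=\operatorname{dist}(y,M)$. For $y$ near $M$, let $\pi(y)$ be the nearest point of $M$ and $z(y)=y-\pi(y)$. Let $\nabla^\top$ denote the component of the gradient in $T_{\pi(y)}M$. We assume:

**(K)** $K\in L^\infty(\mathbb R^N)$ is $C^1$ near $M$ and equals a constant $K_0>0$ on $M$. Near $M$, the function $f=K_0-K$ satisfies, for some $c,C>0$,

$$f\ge c\,d^m,\qquad|\nabla f|\le Cd^{m-1},\qquad|\nabla^\top f|\le Cd^m,\qquad z\cdot\nabla f=mf+o(d^m).$$

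For example, (K) holds if $f=Q\,d^m$ with $m>1$ and $Q$ any positive $C^1$ function. If $K$ is smooth, Taylor's formula in the normal variables shows that the four conditions follow from $c\,d^m\le f\le Cd^m$ alone. Away from $M$, $K$ is an arbitrary bounded function and may change sign.

Write $U_{x,\delta}(y)=(N(N-2))^{\frac{N-2}4}\big(\frac{\delta}{\delta^2+|y-x|^2}\big)^{\frac{N-2}2}$.

**Theorem 1.1.** *Let $N\ge4$ and $2-\frac2{N-1}<m<N-2$, and assume (K). Then (1.1) has solutions $u_n$ with $\int|\nabla u_n|^2\to\infty$. They have the form*

$$u_n=K_0^{-\frac{N-2}4}\sum_{i=1}^{j_n}U_{x_i^n,\delta_i^n}+o(1)\quad\text{in }D^{1,2},\qquad j_n\to\infty,\qquad\max_i\big(d(x^n_i)+\delta_i^n\big)\to0 .$$

*Every subsequential Hausdorff limit of the sets $\{x_1^n,\dots,x^n_{j_n}\}$ is an infinite subset of $M$.*

Stereographic projection from a point outside $M$ and elliptic regularity give the geometric form.

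**Corollary 1.2.** *Let $K\in C^\infty(\mathbb S^N)$ and let $M\subset\mathbb S^N$ be a closed submanifold with $1\le\dim M\le N-1$. Suppose that $K_0-K$ is comparable to $\operatorname{dist}(\cdot,M)^m$ near $M$, where $K_0>0$ and $2\le m<N-2$. Then there are conformal metrics of scalar curvature $K$ with arbitrarily large volume. In particular, this holds if $N\ge5$ and $K$ has a positive Morse–Bott local maximum along $M$.*

The new point is that both $M$ and the leading term of $K$ are arbitrary. The bound $m<N-2$ is sharp for every $N\ge4$, because the examples of [JP] satisfy (K) with $m=N-2$. Their examples also show that $N\ge5$ is sharp in the Morse–Bott case.

For smooth $K$, Theorem 1.1 contains the multiplicity statements of [WY] and [LWY]. For rough $K$, (K) requires control of the gradient of the remainder in (1.2). We do not prescribe the exact number of bubbles, and we do not treat the saddle points of [PWW].

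### Method

Sections 3 and 4 carry out a Lyapunov–Schmidt reduction in the tradition of [Ba, Re], with the number $k$ of bubbles as the large parameter, as in [WY]. Our estimates are uniform in $k$ and allow bubbles of arbitrarily different scales.

Section 5 builds a vector field that confines a min-max argument to the region where the reduction is valid. It refines Bahri's idea of dilating smaller bubbles faster.

Section 6 gives a linking for $k=2^n$. It adapts the binary-tree parity count from the proof of Gromov's waist theorem [Gr, Me].

We do not prove the Palais–Smale condition. Section 7 shows that at least one bubble survives in the limit, and Section 8 shows that the number of survivors tends to infinity.

## 2. One and two bubbles

We normalize $K_0=1$ and put

$$s=N-2,\qquad p=\frac s2,\qquad q=\frac{N+2}{N-2}\le3,\qquad r=\frac{q+1}2\in(1,2].$$

Let $H=D^{1,2}(\mathbb R^N)$ with $\langle u,v\rangle=\int\nabla u\cdot\nabla v$, and let

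$$I(u)=\tfrac12\|u\|^2-\tfrac1{q+1}\int Ku_+^{q+1}.$$

This functional is $C^2$. Its nonzero critical points are nonnegative and locally bounded [BK], hence positive. So they solve (1.1).

Give $\mathbb H=\mathbb R^N\times(0,\infty)$ the hyperbolic metric $\delta^{-2}(|dx|^2+d\delta^2)$. For $\xi=(x,\delta)\in\mathbb H$ set

$$t_\xi(y)=\Big(1+\frac{|y-x|^2}{\delta^2}\Big)^{1/2},\quad\rho=d(x)+\delta,\quad Z_{\xi0}=\delta\partial_\delta U_\xi,\quad Z_{\xi a}=\delta\partial_{x_a}U_\xi\ \ (1\le a\le N).$$

Then $U_\xi=c_N\delta^{-p}t_\xi^{-s}$ with $c_N>1$, and $-\Delta U_\xi=U_\xi^q$. Also $|Z_{\xi a}|\lesssim U_\xi$ and $|\Delta Z_{\xi a}|\lesssim U_\xi^q$. The functions $U_\xi,Z_{\xi0},\dots,Z_{\xi N}$ are mutually orthogonal, with norms independent of $\xi$.

The first three eigenvalues of $-\Delta$ with weight $U_\xi^{q-1}$ are $1$, $q$ and $q(N+4)/N$. The first two eigenspaces are spanned by $U_\xi$ and by the $Z_{\xi a}$ [Re, BE]. Hence

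$$q\int U_\xi^{q-1}v^2\le\frac N{N+4}\|v\|^2+C\langle v,U_\xi\rangle^2+C\sum_a\langle v,Z_{\xi a}\rangle^2 .\tag{2.1}$$

For small $\rho$ define

$$K_\xi=\frac{\int KU_\xi^{q+1}}{\int U_\xi^{q+1}},\qquad\alpha_\xi=K_\xi^{-\frac1{q-1}},\qquad V_\xi=\alpha_\xi U_\xi,\qquad P_\xi=A(K_\xi^{-p}-1),$$

where $A=\|U_\xi\|^2/N$. Then $-\Delta V_\xi=K_\xi V_\xi^q$ and $I(V_\xi)=A+P_\xi$.

**Lemma 2.1.** *As $\rho\to0$, both $g=1-K_\xi$ and $g=P_\xi$ satisfy*

$$g\approx\rho^m,\quad|\nabla_{x,\delta}g|\lesssim\rho^{m-1},\quad|\nabla_x^\top g|\lesssim\rho^m,\quad\big(z(x)\cdot\nabla_x+\delta\partial_\delta\big)g=(m+o(1))g .$$

*Moreover $|K-K_\xi|\lesssim\min\{1,\delta\rho^{m-1}t_\xi^m\}$ and $|K-1|\lesssim\rho\,t_\xi$ on $\mathbb R^N$.*

*Proof.* It suffices to treat $g=1-K_\xi$. Multiplying $f$ by a cutoff equal to $1$ near $M$ changes $g$, $\nabla_xg$ and $\delta\partial_\delta g$ by $O(\delta^N)$. So for the first four claims we may assume that $f$ is $C^1$ and supported near $M$. We have

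$$g=c\int f(y')(1+|y|^2)^{-N}dy,\qquad y'=x+\delta y,\qquad d(y')\le\rho(1+|y|).$$

Since $m<N$, this gives the upper bounds for $|g|$ and $|\nabla_{x,\delta} g|$.

Let $\mathbf n$ be a unit normal at $\pi(x)$ with $z(x)=d(x)\mathbf n$. Then $d(y')\ge\rho/2$ for $|y-\mathbf n|\le1/2$, which gives the lower bound.

For a unit vector $e\in T_{\pi(x)}M$,

$$|e\cdot\nabla f(y')|\lesssim d(y')^m+\delta|y|\,d(y')^{m-1}.$$

This gives the tangential bound. Finally,

$$(z(x)\cdot\nabla_x+\delta\partial_\delta)f(y')=z(y')\cdot\nabla f(y')+(\pi(y')-\pi(x))\cdot\nabla f(y').$$

The vector $\pi(y')-\pi(x)$ has length $O(\delta|y|)$ and normal component $O(\delta^2|y|^2)$. So the right side equals $mf(y')+o(\rho^m)$ for fixed $y$, and it is always $O(\rho^m(1+|y|)^m)$. Dominated convergence gives the fourth claim.

The pointwise bounds follow from $|K(y)-K(x)|\lesssim|y-x|(\rho+|y-x|)^{m-1}$, from its average against $U_\xi^{q+1}$, and from $|K-1|\lesssim d\le\rho t_\xi$. ∎

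We write $U_i,t_i,K_i,\dots$ for the objects attached to $\xi_i=(x_i,\delta_i)$. Put

$$D_{ij}=\delta_i^2+\delta_j^2+|x_i-x_j|^2,\qquad\varepsilon_{ij}=\Big(\frac{\delta_i\delta_j}{D_{ij}}\Big)^p,\qquad h_{ij}=\langle U_i,U_j\rangle=\int U_i^qU_j .$$

**Lemma 2.2.** *We have $h_{ij}=h(\varepsilon_{ij})$, where $h(\varepsilon)\approx\varepsilon$ on $(0,2^{-p}]$ and $\varepsilon h'(\varepsilon)/h(\varepsilon)\to1$ as $\varepsilon\to0$. Also*

$$\int t_i^{3/2}U_i^qU_j\lesssim\varepsilon_{ij}.\tag{2.2}$$

*Proof.* Both $h_{ij}$ and $\varepsilon_{ij}=(2\cosh\operatorname{dist}_{\mathbb H}(\xi_i,\xi_j))^{-p}$ are Möbius invariant. So we may take $\xi_i=(0,1)$ and $\xi_j=(0,1/\tau)$ with $\tau\le1$. Then

$$\varepsilon_{ij}=(\tau+\tau^{-1})^{-p},\qquad h_{ij}=c_N\tau^p\int U_{0,1}^q(1+\tau^2|y|^2)^{-p}.$$

The claims about $h$ follow by dominated convergence. The function $t_i^{3/2}U_i^q$ decays like $t_i^{-N-1/2}$, so its Newtonian potential is $\lesssim U_i$. Hence the integral in (2.2) is $\lesssim\int U_iU_j^q$. ∎

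## 3. Estimates uniform in the number of bubbles

Let $\sigma=\frac{ms}{s-m}-1$. The hypothesis $m>2-\frac2{N-1}$ says exactly that $\sigma>\frac s{s-m}$. So we can fix constants

$$\frac1\sigma<\nu<\nu'<1-\frac ms,\qquad T=\frac{1+\nu'}m,\qquad a_*=\frac1s+\frac{\nu'}m .\tag{3.1}$$

Note that $ma_*<1$.

From now on $\xi=(\xi_1,\dots,\xi_k)\in\mathbb H^k$, with $k\ge1$. Put

$$\mu=\sum_i\rho_i^m+\sum_{i\ne j}\varepsilon_{ij},\qquad\lambda=\log\frac1\mu,\qquad\mathcal D_k=\big\{\xi:\ \mu<\min(\mu_0,k^{-1/\nu})\big\},$$

where $\mu_0$ is a small constant. On $\mathcal D_k$ we have $k\le\mu^{-\nu}\le\mu^{-1}$ and

$$\mu\approx P+E,\qquad\text{where}\quad P=\sum_iP_i,\quad E=\sum_{i<j}h_{ij}.$$

**Convention.** In Sections 3–5, $\xi\in\mathcal D_k$. All constants are independent of $k$ and $\xi$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $\mu\to0$, uniformly in $k$ and $\xi$.

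We treat two settings at once:

* *unweighted:* $\beta=0$ and $b_i=\rho_i^m$;
* *weighted:* $\beta=1/(pa_*\lambda)$ and $b_i=\delta_i\rho_i^{m-1}$.

In both, $\beta=o(1)$ and $k^\beta\lesssim1$. Define

$$S=\sum U_i,\qquad W=\sum V_i,\qquad R_i=S-U_i,\qquad\Psi=\sum U_iR_i,$$

$$w_i=\delta_i^{-p\beta},\qquad\omega=S^\beta,\qquad S_w=\sum w_iU_i,\qquad\Psi_w=\sum w_iU_iR_i,$$

$$E_w=\sum_{i\ne j}w_i\varepsilon_{ij},\qquad G=E_w+\sum w_ib_i,\qquad\kappa_i=\min\{1,b_it_i^m\}\le\rho_it_i .$$

In the unweighted setting $G=\mu$. We have

$$\omega S\lesssim S_w,\qquad\omega\Psi\lesssim\Psi_w,\qquad w_i\le\omega\,t_i^{s\beta}\le\omega\,t_i^{1/2}.\tag{3.2}$$

The first inequality follows from $S^{1+\beta}\le k^\beta\sum U_i^{1+\beta}$. For the second, let $R=\min_iR_i$ and note that $\Psi\le2SR$ and $\Psi_w\ge S_wR$. The third follows from $\omega\ge U_i^\beta$.

We also use the following elementary bounds, for fixed $\gamma>0$:

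$$0\le W^\gamma-V_i^\gamma\lesssim S^{\gamma-1}R_i,\qquad0\le S^\gamma-U_i^\gamma\lesssim S^{\gamma-1}R_i,\qquad S^{q-3}\le\Psi^{r-2}.\tag{3.3}$$

The last holds because $\Psi\le S^2$ and $q\le3$. If $k=1$, all interaction terms below are zero.

**Lemma 3.1.** *We have $J:=\int\omega^{-1}\Psi^{r-2}\Psi_w^2=o(E_w)$. Hence $\int\Psi^{r-1}\Psi_w=o(E_w)$ and $\int\Psi^r=o(\mu)$.*

*Proof.* Let $\gamma=(r-1)/(8r)$. On the set $\{\delta_it_i\le\delta_jt_j\}$ we have $D_{ij}\le4\delta_j^2t_j^2$. Also $\sqrt{D_{ij}}/\delta_i\le\varepsilon_{ij}^{-1/p}$. Thus, on this set,

$$U_iU_j\lesssim\varepsilon_{ij}(\delta_it_i)^{-s}\Big(\frac{\sqrt{D_{ij}}}{\delta_jt_j}\Big)^{p\gamma}\le\varepsilon_{ij}^{1-\gamma}\delta_i^{-s}t_i^{-s-p\gamma}.$$

Since $sr=N$ and $\omega^{-1}\le t_i^{s\beta}/w_i$, the integral of $(U_iU_j)^r/\omega$ over this set is $\lesssim\varepsilon_{ij}^{r-r\gamma}/w_i$. The complement is symmetric, and $w_i/w_j\le\varepsilon_{ij}^{-\beta}$. Therefore

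$$\int\omega^{-1}(U_iU_j)^r\lesssim w_i^{-1}\varepsilon_{ij}^{\,r-(r-1)/4}.$$

Two applications of Hölder's inequality to sums over $i\ne j$ give

$$\Psi^{r-2}\Psi_w^2\le\Big(\sum w_i^{2/r}U_iU_j\Big)^r\le\Big(\sum\varepsilon_{ij}^{3/4}\Big)^{r-1}\sum w_i^2\,\varepsilon_{ij}^{-3(r-1)/4}(U_iU_j)^r .$$

As $\sum\varepsilon_{ij}^{3/4}\le k^{1/2}\mu^{3/4}\le\mu^{1/4}$, we get $J\lesssim\mu^{(r-1)/4}E_w$. The other claims follow from (3.2) and from the case $\beta=0$. ∎

In particular $\|\Psi^{r-1}\|_{L^{N/2}}=o(1)$, so

$$\int\Psi^{r-1}v^2=o(1)\|v\|^2\qquad(v\in H).\tag{3.4}$$

**Lemma 3.2.** *For $v\in H$,*

$$\sum_i\Big\|\frac{U_iv}S\Big\|^2\le\|v\|^2,\qquad\sum_i\int\frac{U_i^q}Sv^2\le\|v\|^2,$$

$$\int|\nabla\log S|^2v^2\le4\|v\|^2,\qquad\int S^{q-1}v^2\lesssim\|v\|^2 .$$

*Consequently, for any functions $g_i$,*

$$\sum_i\int|g_i|U_i^q|v|\le\Big(\sum_i\int g_i^2U_i^qS\Big)^{1/2}\|v\|.\tag{3.5}$$

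*Proof.* By density we may take $v=S\chi$ with $\chi\in C_c^\infty$. Integration by parts gives

$$\|v\|^2=\int S^2|\nabla\chi|^2+\sum_i\int SU_i^q\chi^2\ge\sum_i\int\big(U_i^2|\nabla\chi|^2+U_i^{q+1}\chi^2\big)=\sum_i\|U_i\chi\|^2 .$$

This proves the first two inequalities. The third follows from

$$0\le\int\frac{-\Delta S}{S}\,v^2=2\int v\nabla v\cdot\nabla\log S-\int v^2|\nabla\log S|^2 .$$

By (3.3), $S^{q-1}=\sum U_i^q/S+O(\Psi^{r-1})$, so (3.4) gives the fourth. Finally, (3.5) follows from the second inequality by Cauchy–Schwarz. ∎

**Lemma 3.3.** *Let $e_i=S^{q-2}U_iR_i+\kappa_iU_i^q$. Then*

$$\sum_i\int\big(\omega^{1/2}+w_i\omega^{-1/2}\big)e_i|v|=o(G^{1/2})\|v\| .$$

*Proof.* By (3.2) and (3.3), the first summands of the $e_i$ contribute at most a constant times

$$\int\omega^{-1/2}S^{q-2}\Psi_w|v|\le J^{1/2}\Big(\int S^{q-1}v^2\Big)^{1/2}.$$

For the second summands use (3.5). By (3.2), the sum on its right side is bounded by a constant times

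$$\sum_{i,j}(w_i+w_j)\int t_i^{1/2}\kappa_i^2U_i^qU_j .$$

For $j=i$ use $\kappa_i^2\le\rho_ib_it_i^{m+1}$ and $m+\frac32<N$. For $j\ne i$ use $\kappa_i^2\le\rho_it_i$ and (2.2). The total is $\lesssim G\max\rho_i$. ∎

Let $B(u,v)=\langle u,v\rangle-q\int KW^{q-1}uv$. This form is uniformly bounded by Lemma 3.2. Let $H_\xi$ be the orthogonal complement of all the $Z_{ia}$. Coefficient vectors carry the Euclidean norm.

**Lemma 3.4.** *For $\ell\in H^*$ and $\gamma\in\mathbb R^{k(N+1)}$, the system*

$$B(\phi,\cdot)-\sum c_{ia}\langle Z_{ia},\cdot\rangle=\ell,\qquad\langle Z_{ia},\phi\rangle=\gamma_{ia}$$

*has a unique solution $(\phi,c)$, and $\|\phi\|+|c|\lesssim\|\ell\|+|\gamma|$.*

*Proof.* The absolute values of the off-diagonal entries of the Gram matrix of $\{U_i,Z_{ia}\}$ sum to $O(\mu)$. So it suffices to show that $B$ is uniformly invertible on $H_\xi$.

The centres lie in a bounded set, so $(\sum\delta_i^p)^2\lesssim\mu$. Hence $S\lesssim\mu^{1/2}(1+|y|)^{-s}$ outside any fixed neighbourhood of $M$. Since $K$ is close to $1$ near $M$ and $\alpha_i=1+o(1)$, it follows that

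$$B(v,v)=\|v\|^2-q\int S^{q-1}v^2+o(1)\|v\|^2 .$$

Let $H^+$ be the orthogonal complement of all the $U_i$ and $Z_{ia}$. For $v\in H^+$ put $v_i=U_iv/S$. By (3.3) and (3.4),

$$\int S^{q-1}v^2=\sum_i\int U_i^{q-1}v_i^2+o(1)\|v\|^2 .$$

Since $v-v_i=R_iv/S$, Lemma 3.3 with $\beta=0$ gives

$$\sum_i\Big(|\langle v_i,U_i\rangle|+\sum_a|\langle v_i,Z_{ia}\rangle|\Big)\lesssim\int S^{q-2}\Psi|v|=o(1)\|v\|.$$

Apply (2.1) to each $v_i$ and use $\sum\|v_i\|^2\le\|v\|^2$. This gives $B(v,v)\ge(\frac4{N+4}-o(1))\|v\|^2$ on $H^+$.

Now let $v=\sum\theta_iU_i$. Since $(\sum\theta_iU_i^q)^2\le S^q\sum\theta_i^2U_i^q$,

$$\|v\|^4=\Big(\int v\sum\theta_iU_i^q\Big)^2\le\int S^{q-1}v^2\cdot\sum\theta_i^2\int U_i^qS=(1+o(1))\|v\|^2\int S^{q-1}v^2 .$$

So $B(v,v)\le(1-q+o(1))\|v\|^2$. Projecting $v$ onto $H_\xi$ changes it by $O(\mu)\|v\|$. The same bound therefore holds on the projection $H^-$ of $\operatorname{span}\{U_i\}$.

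Finally, $H_\xi=H^+\oplus H^-$ orthogonally, and $B(v^++v^-,v^+-v^-)\gtrsim\|v^+\|^2+\|v^-\|^2$. ∎

## 4. The reduced energy

Put

$$e=K\Big(W^q-\sum V_i^q\Big)+\sum(K-K_i)V_i^q,\qquad\mathcal N=(W+\phi)_+^q-W^q-qW^{q-1}\phi .$$

Then $I'(W+\phi)v=B(\phi,v)-\int(e+K\mathcal N)v$. By (3.3) and Lemma 2.1, $|e|\lesssim\sum e_i$. For every $\theta>0$,

$$|\mathcal N|\lesssim(S+|\phi|)^{q-2}\phi^2,\qquad|\partial_\phi\mathcal N|\le\theta S^{q-1}+C_\theta|\phi|^{q-1}.\tag{4.1}$$

**Proposition 4.1.** *There is $r_1>0$, independent of $k$, such that for each $\xi\in\mathcal D_k$ there is a unique pair $(\phi,c)$ with*

$$\phi\in H_\xi,\qquad\|\phi\|\le r_1,\qquad I'(W+\phi)=\sum c_{ia}\langle Z_{ia},\cdot\rangle .\tag{4.2}$$

*It is $C^1$ in $\xi$. In both settings, $\psi=\omega^{1/2}\phi$ and $\hat c_{ia}=w_i^{1/2}c_{ia}$ satisfy*

$$\|\psi\|+|\hat c|=o(G^{1/2}).\tag{4.3}$$

*The function $F(\xi)=I(W+\phi)-kA$ is $C^1$ and invariant under permutations. Its hyperbolic gradient satisfies $\|I'(W+\phi)\|\lesssim|\nabla F|$.*

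*Proof.* By (4.1) and Lemma 3.2, the map $\phi\mapsto K\mathcal N\in H^*$ has Lipschitz constant $\lesssim\theta+C_\theta r_1^{q-1}$ on the ball of radius $r_1$. Lemmas 3.3 and 3.4 and the contraction principle give existence, uniqueness and $\|\phi\|+|c|=o(\mu^{1/2})$. The implicit function theorem gives $C^1$ dependence, and uniqueness gives permutation invariance.

*The weighted estimate.* Multiplication by $\omega^{1/2}$ preserves $H$, by Lemma 3.2 and because $S$ is bounded. With $g=\frac\beta2\nabla\log S$,

$$B(\psi,v)-B(\phi,\omega^{1/2}v)=\int\big(\psi\,g\cdot\nabla v-v\,g\cdot\nabla\psi+|g|^2\psi v\big)=O(\beta)\|\psi\|\|v\|.$$

Test (4.2) with $\omega^{1/2}v$. By Lemma 3.3, (4.1) and $\|\phi\|=o(1)$,

$$B(\psi,v)-\sum\hat c_{ia}\langle Z_{ia},v\rangle=o\big(G^{1/2}+\|\psi\|\big)\|v\|-\sum c_{ia}\int\Delta Z_{ia}\,(\omega^{1/2}-w_i^{1/2})v .\tag{4.4}$$

On $\{R_i\le U_i\}$ we have $|\log(\omega/w_i)|\lesssim\beta(1+\log t_i)$, and so $|(\omega/w_i)^{\pm1/2}-1|\lesssim\beta t_i^{1/4}$. On $\{R_i>U_i\}$ we have $S\le2R_i$ and $(\omega+w_i)S\lesssim\sum_{j\ne i}(w_i+w_j)U_j$. With (2.2) and (3.2), these facts give

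$$\int(\omega^{1/2}-w_i^{1/2})^2U_i^qS\lesssim\beta^2w_i+E_w,\qquad\int\big(1-(w_i/\omega)^{1/2}\big)^2U_i^qS\lesssim\beta^2+\mu .$$

By the first bound and (3.5), the last term of (4.4) is $O(\beta|\hat c|+|c|E_w^{1/2})\|v\|$. Since $\phi\in H_\xi$,

$$\langle Z_{ia},\psi\rangle=-\int\Delta Z_{ia}\big(1-(w_i/\omega)^{1/2}\big)\psi .$$

The second bound and Cauchy–Schwarz therefore give

$$\sum_{i,a}\langle Z_{ia},\psi\rangle^2\lesssim(\beta^2+\mu)\sum_i\int\frac{U_i^q}S\psi^2=o(1)\|\psi\|^2 .$$

Lemma 3.4 now yields $\|\psi\|+|\hat c|=o(G^{1/2}+\|\psi\|+|\hat c|)$. This proves (4.3).

*The gradient.* Let $\partial_{jb}$ be the hyperbolic unit vector with $\partial_{jb}U_j=Z_{jb}$. Differentiating the orthogonality conditions gives

$$\partial_{jb}F=\sum_{i,a}c_{ia}\langle Z_{ia},\partial_{jb}V_j\rangle-\sum_ac_{ja}\langle\partial_{jb}Z_{ja},\phi\rangle .$$

The matrix acting on $c$ is $\operatorname{diag}(\|Z_{ia}\|^2)+o(1)$ in operator norm. So $\|I'(W+\phi)\|\lesssim|c|\lesssim|\nabla F|$. ∎

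Call $Y$ *admissible* if it is a smooth vector field, tangent to $M$, with compact support in a tubular neighbourhood where (K) holds. Put $\widehat Y=\sum_iY(x_i)\cdot\nabla_{x_i}$.

**Proposition 4.2.** *The remainder $\mathcal T=F-P+E$ satisfies:*

1. *$\mathcal T=o(\mu)$.*
2. *In either setting, $X\mathcal T=o(G)$ for every tangent vector $X=(X_1,\dots,X_k)$ whose components have hyperbolic length $\lesssim w_i$.*
3. *$\widehat Y\mathcal T=o(\mu)$ for each fixed admissible $Y$.*

*Proof.* Let $\mathcal L(\xi,\phi,c)=I(W+\phi)-\sum c_{ia}\langle Z_{ia},\phi\rangle$. Its derivatives in $\phi$ and $c$ vanish at the solution of (4.2). So, when differentiating $F$, we may freeze $(\phi,c)$ or move it along any differentiable curve. For arbitrary $(\phi,c)$, direct expansion gives

$$\begin{aligned}\mathcal L-kA-P+E={}&\sum_{i\ne j}\int g_{ij}U_i^qU_j-\int K\mathcal R+\tfrac12\|\phi\|^2\\&-\int e\phi-\int K\mathcal Q+\sum c_{ia}\int\Delta Z_{ia}\,\phi,\end{aligned}\tag{4.5}$$

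where

$$g_{ij}=\frac{1+\alpha_i\alpha_j}2-K\alpha_i^q\alpha_j,\qquad\mathcal R=\frac{W^{q+1}-\sum V_i^{q+1}}{q+1}-\sum_{i\ne j}V_i^qV_j,$$

$$\mathcal Q=\frac{(W+\phi)_+^{q+1}-W^{q+1}}{q+1}-W^q\phi .$$

We have $|g_{ij}|\le o(1)t_i$, $|\mathcal Q|\lesssim(S+|\phi|)^{q-1}\phi^2$ and $\partial_W\mathcal Q=\mathcal N$. Moreover,

$$\Big|\frac{\partial\mathcal R}{\partial V_i}\Big|=\Big|W^q-\sum_jV_j^q-qV_i^{q-1}(W-V_i)\Big|\lesssim R_i\Psi^{r-1}.\tag{4.6}$$

Indeed, if $R_i\le U_i$, the left side is $\lesssim U_i^{q-2}R_i^2+R_i^q\lesssim R_i(U_iR_i)^{r-1}$. If $R_i>U_i$, it is $\lesssim S^{q-2}\Psi+U_i^{q-1}R_i$, and we use (3.3), $S\le 2R_i$ and $U_i^2\le\Psi$. Since $\mathcal R$ is homogeneous in the $V_i$, Euler's identity then gives $|\mathcal R|\lesssim\Psi^r$.

*Part 1.* Each term of (4.5) is $o(\mu)$, even with absolute values inside the integrals. This follows from (2.2), Lemmas 3.1–3.3 and (4.3) in the unweighted setting.

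*Part 2.* Freeze $(\phi,c)$. We have $|XU_i|+|XV_i|\lesssim w_iU_i$ and $|XK_i|\lesssim w_ib_i$. We differentiate (4.5) term by term.

The first term contributes $o(E_w)$ by (2.2). So does the second, since $|X\mathcal R|\lesssim\Psi_w\Psi^{r-1}$ by (4.6). The third is constant.

For the fourth term,

$$Xe=\sum_i\Big[qK(W^{q-1}-V_i^{q-1})XV_i+q(K-K_i)V_i^{q-1}XV_i-(XK_i)V_i^q\Big].$$

So $|Xe|\lesssim\sum w_ie_i$, and Lemma 3.3 gives $\int|Xe||\phi|=o(G^{1/2})\|\psi\|=o(G)$.

By (3.2), (3.5) and (2.2), the last term contributes at most a constant times

$$\sum|\hat c_{ia}|\int t_i^{1/4}U_i^q|\psi|\lesssim|\hat c|\,\|\psi\|=o(G).$$

It remains to bound $\int|X\mathcal Q|\lesssim\int S_w(S+|\phi|)^{q-2}\phi^2$. Let

$$\gamma=\min\{1,q-1\},\qquad\Theta=\sum_it_i^{1/2}U_i\mathbf 1_{\{t_i>k^2\}}.$$

Then $\|\Theta\|_{L^{q+1}}\lesssim k\cdot k^{1-2p}\le1$. By (3.2) and $k^\beta\lesssim1$, we have $\sum w_i^{1/\gamma}U_i\lesssim\omega^{1/\gamma}(S+\Theta)$. Hölder's inequality gives $S_w\lesssim\omega S^{1-\gamma}(S+\Theta)^\gamma$. Since $q-1-\gamma\ge0$,

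$$\int S_w(S+|\phi|)^{q-2}\phi^2\lesssim\int(S+\Theta+|\phi|)^{q-1}\psi^2\lesssim\|\psi\|^2=o(G).$$

*Part 3.* Work in the unweighted setting, and let $\Phi_\theta$ be the flow of $Y$. By (4.2) and [BK], $\phi\in H^2_{\rm loc}$. So $\theta\mapsto\phi\circ\Phi_{-\theta}$ is differentiable in $H$.

Evaluate (4.5) at the centres $\Phi_\theta(x_i)$, the scales $\delta_i$, the function $\phi\circ\Phi_{-\theta}$ and the fixed vector $c$. Then substitute $y\mapsto\Phi_\theta(y)$ in all integrals. After this substitution $\phi$ does not depend on $\theta$, and $D\Phi_\theta$ has a bounded $\theta$-derivative.

Denote the derivatives of the other factors at $\theta=0$ by a dot. Since $|Y(y)-Y(x_i)|\lesssim|y-x_i|$,

$$|\dot U_i|\lesssim U_i,\qquad|(\Delta Z_{ia})^{\textstyle\cdot}|\lesssim U_i^q .$$

The normal component of $Y$ is $O(d)$. So (K) and Lemma 2.1 give, for every $i$,

$$|\dot K|=|Y\cdot\nabla K|\lesssim\min\{1,d^m\}\le\kappa_i,\qquad|\dot K_i|\lesssim\rho_i^m .$$

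Therefore $|\dot g_{ij}|\le o(1)t_i$, $|\dot{\mathcal R}|\lesssim\Psi^r$, $|\dot e|\lesssim\sum e_i$ and $|\dot{\mathcal Q}|\lesssim(S+|\phi|)^{q-1}\phi^2$. The derivative of each term thus obeys the bound used for that term in Part 1. ∎

## 5. Two descent directions

Dilating all scales at the same rate does not increase the interaction of concentric bubbles. So smaller bubbles must be dilated faster, which raises $P$ more. The bound $k\le\mu^{-\nu}$ keeps this cost low enough.

**Lemma 5.1.** *Let $P_\sharp=\sum_{\delta_i\ge\mu^T}P_i$. At each $\xi\in\mathcal D_k$ there is a tangent vector $X$ with $X\delta_i>0$ for all $i$ and*

$$XE\ge(1-o(1))E,\qquad XF\le ma_*P_\sharp-E+o(\mu).$$

*Proof.* Work in the weighted setting. Write $\delta_i=\mu^{\tau_i}$, so that $\tau_i\ge1/m$ and $w_i=e^{\tau_i/a_*}$. Put $a_i=a(\tau_i)$, where

$$a(\tau)=\begin{cases}\frac1s+\tau-\frac1m,&\frac1m\le\tau\le T,\\[2pt] a_*e^{(\tau-T)/a_*},&\tau\ge T.\end{cases}$$

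Then $a(T)=a_*$, $a\ge1/s$, $a'\ge1$, $(\log a)'\ge1/a_*$ and $a_i\approx w_i$.

By Lemma 2.1 there is $L\ge1$ with $|\delta_i\partial_{\delta_i}P_i|\le L(\delta_i/\rho_i)P_i$. Let $\Lambda=1+L$ and define

$$X_i=\begin{cases}a_i\big(\delta_i\partial_{\delta_i}+z(x_i)\cdot\nabla_{x_i}\big)&\text{if }d(x_i)\le L\delta_i\quad\text{(type 1)},\\ a_i\,\delta_i\partial_{\delta_i}&\text{if }L\delta_i<d(x_i)\le\Lambda L\delta_i\quad\text{(type 2)},\\ \Lambda a_i\,\delta_i\partial_{\delta_i}&\text{if }d(x_i)>\Lambda L\delta_i\quad\text{(type 3)}.\end{cases}$$

The hyperbolic length of $X_i$ is $\lesssim w_i$.

*The term $P$.* For every type, $X_iP_i\le(m+o(1))a_iP_i$ and $|X_iP_i|\lesssim w_ib_i$. If $\delta_i\ge\mu^T$, then $a_i\le a_*$. If $\delta_i<\mu^T$, then $w_i\delta_i\lesssim\mu^T$, so Hölder's inequality gives

$$\sum_{\delta_i<\mu^T}w_ib_i\lesssim\mu^Tk^{1/m}\mu^{1-1/m}\le\mu^{1+(\nu'-\nu)/m}.$$

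Hence

$$XP\le ma_*P_\sharp+o(\mu),\qquad\sum_iw_ib_i\lesssim\mu .\tag{5.1}$$

*The term $E$.* Consider a pair $i\ne j$ with $\delta_j\le\delta_i$, so that $a_j\ge a_i$. Write $D=D_{ij}$. We claim that

$$X\log\varepsilon_{ij}\ge1-o(1)\qquad\text{and}\qquad X\log\varepsilon_{ij}\gtrsim a_j .\tag{5.2}$$

We have $X\log\varepsilon_{ij}=p(\Gamma_i+\Gamma_j)$, where

$$\Gamma_i=\Big(1-\frac{2\delta_i^2}D\Big)X\log\delta_i-\frac{2(x_i-x_j)\cdot Xx_i}D=\Big(1+O\Big(\frac{\delta_i}{\sqrt D}\Big)\Big)X\log\delta_i$$

and $\Gamma_j$ is defined symmetrically. Since $\delta_j^2/D\le\mu^{1/p}$, we always have $\Gamma_j=(1+o(1))X\log\delta_j$.

If $D\ge\lambda\delta_i^2$, then $\Gamma_i+\Gamma_j\ge(1-o(1))(a_i+a_j)$. This gives (5.2), because $a_i+a_j\ge1/p$.

Suppose that $D<\lambda\delta_i^2$. Then $\delta_j/\delta_i\le\lambda\mu^{1/p}$, so $\tau_j-\tau_i\ge1/p-o(1)$. Hence $a_j-a_i\ge1/p-o(1)$ and $a_j-a_i\gtrsim a_j$. It therefore suffices to prove

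$$\Gamma_i+\Gamma_j\ge a_j-a_i-o(a_j).$$

For every type, $\Gamma_i\ge-\Lambda a_i$. This settles the case where $j$ has type 3. Otherwise $d(x_j)\lesssim\delta_j=o(\delta_i)$, and there are three cases.

* If $i$ has type 3, then $|x_i-x_j|\ge d(x_i)-d(x_j)\ge\delta_i$, so $\Gamma_i\ge0$.
* If $i$ has type 2, then $\Gamma_i\ge-a_i$.
* If $i$ has type 1, then $|z(x_i)|\le|x_i-x_j|+d(x_j)$. So $\delta_i^2+(x_i-x_j)\cdot z(x_i)\le(1+o(1))D$, and $\Gamma_i\ge-(1+o(1))a_i$.

This proves (5.2). By Lemma 2.2, $XE\ge(1-o(1))E$ and $XE\gtrsim E_w$. Thus $G\lesssim XE+\mu$, and Proposition 4.2 gives

$$XF\le XP-(1-o(1))XE+o(\mu).$$

Now apply (5.1). ∎

For admissible $Y$ put $\overline Y=\widehat Y+\sum_i\delta_i\partial_{\delta_i}$. Proposition 4.2 and a direct computation give

$$\overline YF=\overline YP-\overline YE+o(\mu),\tag{5.3}$$

$$\overline Y\log\varepsilon_{ij}=s\,\frac{|x_i-x_j|^2-(x_i-x_j)\cdot(Y(x_i)-Y(x_j))}{D_{ij}}=O(1).\tag{5.4}$$

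**Lemma 5.2.** *If $\max_i\delta_i<\mu^T$, there is a tangent vector $X'$ with $X'\delta_i>-\delta_i$ for all $i$ and $X'F\le-c\mu$. Here $c>0$ is a constant.*

*Proof.* Take an admissible $Y$ equal to $z$ near $M$. By Lemma 2.1, (5.3) and (5.4), $\overline YF\ge mP-CE-o(\mu)$. Since $P_\sharp=0$, the vector $X'=(C+1)X-\overline Y$ satisfies $X'F\le-mP-E+o(\mu)$. ∎

## 6. A linking lemma

Take a smooth triangulation of $M$ [Wh]. Map its vertices to points in general position in $\mathbb R^{l-1}$, and extend affinely over each simplex. This gives a continuous map $g:M\to\mathbb R^{l-1}$ of rank $l-1$ on each $l$-simplex. (For $l=1$, $g$ is constant.) Each fibre meets each $l$-simplex in at most a segment. So every fibre is a union of boundedly many arcs of bounded length. Put

$$\mathcal C=\{\mathbf x\in M^k:\ g(x_1)=\dots=g(x_k)\},\qquad\iota(\mathbf x,\delta)=\big((x_1,\delta),\dots,(x_k,\delta)\big).$$

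For large $k$, each fibre can be partitioned into at most $k/2$ sets of diameter $O(1/k)$. So for $\mathbf x\in\mathcal C$ at least $k/2$ pairs satisfy $|x_i-x_j|\lesssim1/k$. Hence

$$E(\iota(\mathbf x,\delta))\gtrsim k(k\delta)^s\qquad(\mathbf x\in\mathcal C,\ k\delta\le1).\tag{6.1}$$

On the interior $\Omega$ of one $l$-simplex, choose affine coordinates centred at an interior point so that $g-g(0)$ is the projection onto the first $l-1$ coordinates. Choose $\varrho>0$ so that $\Omega$ contains the closed coordinate ball of radius $\varrho$.

Let $k=2^n$ and identify $\{1,\dots,k\}$ with the leaves of the complete binary tree of height $n$. For $\mathbf x\in\Omega^k$ and a vertex $v$, let $\bar x_v$ be the coordinate average of the $x_i$ below $v$. For each of the $k-1$ internal vertices $v$, with children $v'$ and $v''$, put $\Delta_v=\bar x_{v'}-\bar x_{v''}$.

Each $x_i$ equals $\bar x_{\rm root}+\sum\pm\frac12\Delta_v$, where the sum runs over its ancestors. So $(\bar x_{\rm root},(\Delta_v))$ are linear coordinates on $(\mathbb R^l)^k$. Define

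$$\mathcal P=\{\mathbf x:\ \bar x_{\rm root}=0,\ \ |\Delta_v|=\varrho\,3^{-\operatorname{depth}v}\text{ for all internal }v\}.$$

This is a compact subset of $\Omega^k$. Its configurations consist of distinct points, because $3^{-j}>\sum_{i>j}3^{-i}$. For small $\tau>0$ define the closed set

$$\mathcal B=\Big\{\xi\in\mathbb H^k:\ \sum_i\rho_i^m=\tau,\ \ (\pi(x_1),\dots,\pi(x_k))\in\mathcal P\Big\}.$$

**Lemma 6.1.** *Let $0<k\delta_-^m<\tau<k\delta_+^m$. Let $\mathcal A\subset\mathbb H^k$ be disjoint from $\mathcal B$. Suppose that $\iota(\mathbf x,\delta)\in\mathcal A$ for every $(\mathbf x,\delta)\in\mathcal C\times[\delta_-,\delta_+]$ such that $\delta=\delta_\pm$ or two of the $x_i$ coincide.*

*Let $\Phi_\theta$, $0\le\theta\le1$, be a continuous permutation-equivariant homotopy of $\mathbb H^k$ with $\Phi_0=\mathrm{id}$ and $\Phi_\theta(\mathcal A)\subset\mathcal A$. Then $\Phi_1(\iota(\mathcal C\times[\delta_-,\delta_+]))$ meets $\mathcal B$.*

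*Proof.* Let $O$ be the relatively open set of $(\mathbf x,\delta,\theta)\in M^k\times(\delta_-,\delta_+)\times[0,1]$ with the following two properties:

* the $x_i$ are distinct;
* all centres $x_i'$ of $\xi'=\Phi_\theta(\iota(\mathbf x,\delta))$ lie in the tubular neighbourhood and project into $\Omega$.

The automorphism group $\mathfrak G$ of the tree has order $2^{k-1}$ and acts freely on $O$. Write $\mathbf x''=(\pi(x'_i))_i$, and map $O$ to

$$\big((\mathbb R^{l-1})^k/\text{diagonal}\big)\oplus\mathbb R^l\oplus\mathbb R^{k-1}\oplus\mathbb R$$

by

$$\Big([g(x_1),\dots,g(x_k)],\ \ \bar x_{\rm root}(\mathbf x''),\ \ \big(|\Delta_v(\mathbf x'')|-\varrho3^{-\operatorname{depth}v}\big)_v,\ \ \sum_i\rho(\xi_i')^m-\tau\Big).$$

This map is equivariant, where $\mathfrak G$ acts on the target by permuting leaves and internal vertices. It therefore defines a continuous section of a vector bundle of rank $kl+1$ over $O/\mathfrak G$. This quotient is a manifold of dimension $kl+2$, with boundary at $\theta=0,1$.

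The zeros are the points with $\mathbf x\in\mathcal C$ and $\xi'\in\mathcal B$. These conditions define a closed subset of the compact set $\mathcal C\times[\delta_-,\delta_+]\times[0,1]$. That subset lies in $O$, by the assumptions on $\mathcal A$. So the zero set is compact.

At $\theta=0$ the equations say that the first $l-1$ components of each $\Delta_v$ vanish, that $\bar x_{\rm root}=0$, that $|\Delta_v|=\varrho3^{-\operatorname{depth}v}$, and that $k\delta^m=\tau$. There is one choice of sign for each internal vertex. So there are exactly $2^{k-1}$ solutions, all nondegenerate, and they form a single orbit.

Suppose that there is no zero at $\theta=1$. Perturb the section, on a compact neighbourhood of its zero set, to be smooth near its zeros and transverse to the zero section. This can be done keeping one zero at $\theta=0$ and none at $\theta=1$. The new zero set is a compact one-dimensional manifold with exactly one boundary point, which is impossible. ∎

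## 7. Existence of solutions

Fix $\sigma'$ with $1/\nu<\sigma'<\sigma$.

**Proposition 7.1.** *For every large $k=2^n$ there are $1\le j\le k$ and $\xi\in\mathcal D_j$ such that $\mu(\xi)\lesssim k^{-\sigma'}$ and the corresponding function $W+\phi$ solves (1.1).*

*Proof.* Put $\eta=k^{-\sigma'}$ and $\delta_+=C_1k^{-s/(s-m)}$. Then $k\delta_+^m=C_1^mk^{-\sigma}$.

**Step 1: the levels.** Let $\mathbf x\in\mathcal C$ and $\delta\le\delta_+$. Suppose that $E\le\eta$ at $\iota(\mathbf x,\delta)$. For large $k$ we then have $\mu\lesssim\eta$, so this point lies in $\mathcal D_k$. By Proposition 4.2,

$$F\le C_2k\delta^m-\tfrac12E .\tag{7.1}$$

At $\delta=\delta_+$, (6.1) gives $E\gtrsim C_1^{s-m}k\delta_+^m$. Fix $C_1$ so large that the right side of (7.1) is then negative. Put $c_+=C_2k\delta_+^m$. Then $c_+=o(\eta)$ as $k\to\infty$.

Now fix a large $k$. For small $\tau$ the centres of configurations in $\mathcal B$ are uniformly separated, so $E\le C_k\tau^{s/m}$ on $\mathcal B$. Also $P\approx\tau$ there. Since $m<s$, we can choose $\tau<k\delta_+^m$ and $c_-\in(0,c_+)$ so that

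$$\mathcal B\subset\mathcal D_k,\qquad E\le\eta\ \text{ and }\ F\ge c_-\ \text{ on }\mathcal B .$$

Then choose $\delta_->0$ with $k\delta_-^m<\tau$ and $C_2k\delta_-^m<c_-$. Define

$$\mathcal A=\{\xi\in\mathbb H^k:E>\eta\}\cup\{\xi\in\mathcal D_k:F<c_-\},$$

$$\mathcal K=\{\xi\in\mathcal D_k:\ E\le\eta,\ \ c_-\le F\le c_+\}.$$

If two of the $x_i$ coincide, then $E(\iota(\mathbf x,\delta))\ge h(2^{-p})>\eta$. So $\mathcal A$ satisfies the assumptions of Lemma 6.1. By (7.1),

$$\iota(\mathcal C\times[\delta_-,\delta_+])\subset\mathcal A\cup\mathcal K .\tag{7.2}$$

Since $F=P-E+o(\mu)$, we have $c_-\lesssim\mu\lesssim\eta$ on $\mathcal K$. As $\eta=o(k^{-1/\nu})$, the set $\mathcal K$ is closed in $\mathbb H^k$.

**Step 2: a Palais–Smale sequence.** We claim that there is a sequence in $\mathcal K$ along which

$$|\nabla F|\to0\qquad\text{and}\qquad\max_i\delta_i\ge\mu^T .\tag{7.3}$$

Suppose not. Then there is $\gamma>0$, possibly depending on $k$, such that each $\xi\in\mathcal K$ has a tangent vector $v$ with

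$$vF<-\gamma,\qquad v\delta_i>-2\delta_i\ \text{ for all }i,\qquad vE>0\ \text{ if }E\ge\eta .\tag{7.4}$$

To see this, consider three cases.

* If $E=\eta$, then $P\le\eta+o(\eta)$. The vector of Lemma 5.1 has $XE>0$ and $XF\le-(1-ma_*-o(1))\eta$.
* If $E<\eta$ and $\max\delta_i<\mu^T$, use Lemma 5.2 and $\mu\gtrsim c_-$.
* Otherwise use the hyperbolic unit vector $-\nabla F/|\nabla F|$.

The conditions (7.4) are convex in $v$ and persist in a neighbourhood of $\xi$. A partition of unity and averaging over permutations give a smooth equivariant vector field satisfying (7.4) on an invariant neighbourhood of $\mathcal K$ in $\mathcal D_k$. Multiply it by an invariant cutoff with values in $[0,1]$, equal to $1$ on $\mathcal K$ and supported in that neighbourhood. Extend it by zero to $\mathbb H^k$.

Points outside $\mathcal D_k$ are fixed, so trajectories starting in $\mathcal D_k$ stay there. Along them the centres and scales are bounded, and $(\log\delta_i)'\ge-2$. Hence the flow exists for all positive times.

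The flow does not increase $F$, and it does not decrease $E$ on $\{E>\eta\}$. So it maps $\mathcal A$ into itself. A trajectory starting in $\mathcal K$ stays in $\mathcal K$ until it enters $\mathcal A$, and meanwhile $F$ decreases at rate at least $\gamma$. So the flow at time $c_+/\gamma$ maps $\mathcal A\cup\mathcal K$ into $\mathcal A$. By (7.2), this contradicts Lemma 6.1.

**Step 3: the limit.** Take a sequence as in (7.3), with $k$ still fixed. Along a subsequence all centres and scales converge, and the corrections $\phi$ converge weakly to some $\phi_\infty$. Since $\max\delta_i\ge\mu^T\gtrsim c_-^T$, at least one scale has a positive limit.

Let $\xi\in\mathbb H^j$, $1\le j\le k$, consist of the limits of the bubbles whose scales do not tend to zero. Then $\mu(\xi)\lesssim\eta$, so $\xi\in\mathcal D_j$.

The other bubbles tend weakly to zero. By Proposition 4.1 and the weak sequential continuity of $I'$, the function $u=W_\xi+\phi_\infty$ is a critical point of $I$. Moreover $\phi_\infty\in H_\xi$ and $\|\phi_\infty\|\le r_1$. By uniqueness, $\phi_\infty$ is the correction attached to $\xi$ in Proposition 4.1. Since $\|W_\xi\|\gtrsim1$ and $\|\phi_\infty\|=o(1)$, we have $u\ne0$. ∎

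## 8. Proof of Theorem 1.1

Proposition 7.1 gives solutions $u_n$ and points $\xi^n\in\mathcal D_{j_n}$ with $\mu(\xi^n)\to0$. By the chain rule, each $\xi^n$ is a critical point of $F$ on $\mathcal D_{j_n}$. Moreover,

$$\Big\|u_n-\sum_iU_i\Big\|\lesssim\sum_i\rho_i^m+\|\phi\|\to0,\qquad\Big\|\sum_iU_i\Big\|^2=j_nNA+o(1).$$

It remains to show that no subsequence of the sets of centres converges to a finite set. This also gives $j_n\to\infty$, and hence $\|u_n\|\to\infty$.

Suppose that a subsequence converges to a finite set $\mathcal F\subset M$. Choose an admissible $Y$ such that, near each $x_0\in\mathcal F$,

$$Y(y)=z(y)+\Pi_y(y-x_0),$$

where $\Pi_y$ is the orthogonal projection onto $T_{\pi(y)}M$. Then $DY(x_0)=\mathrm{Id}$. The tangential part of $Y(x_i)$ tends to zero uniformly in $i$. So Lemma 2.1 gives

$$\overline YP=(m+o(1))P .$$

Group the centres into clusters according to the nearest point of $\mathcal F$. For $i,j$ in the same cluster, (5.4) gives $\overline Y\log\varepsilon_{ij}=o(1)$, and also $D_{ij}=o(1)$. The number of clusters is fixed and $m<s$, so

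$$\sum_{\text{different clusters}}\varepsilon_{ij}\lesssim\Big(\sum_i\delta_i^p\Big)^2\lesssim\sum_i\delta_i^s+\sum_{i\ne j\text{ in one cluster}}D_{ij}^p\,\varepsilon_{ij}=o(\mu).$$

Thus $\overline YE=o(\mu)$. Since $\overline YF=0$, (5.3) gives $P=o(\mu)$. Since $XF=0$, Lemma 5.1 gives $E\le P+o(\mu)=o(\mu)$. This contradicts $P+E\approx\mu$, and the theorem is proved. ∎

**Remark.** If $M$ is a sphere centred at the origin, then $u_n$ is non-radial for large $n$, as in [WY]. Indeed, some rotation moves $\xi_1^n$ to a point $\xi'$ at hyperbolic distance $1$. Then $\langle u_n,U_{\xi_1^n}\rangle\to NA$, while $\langle u_n,U_{\xi'}\rangle$ has a strictly smaller limit.

## References

[Ba] A. Bahri, *Critical Points at Infinity in Some Variational Problems*, Pitman Research Notes in Mathematics 182, Longman, 1989.

[BE] G. Bianchi and H. Egnell, A note on the Sobolev inequality, *J. Funct. Anal.* 100 (1991), 18–24.

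[BK] H. Brezis and T. Kato, Remarks on the Schrödinger operator with singular complex potentials, *J. Math. Pures Appl.* 58 (1979), 137–151.

[DMW] L. Duan, M. Musso and S. Wei, Doubling the equatorial for the prescribed scalar curvature problem on $\mathbb S^N$, arXiv:2205.14482.

[Gr] M. Gromov, Isoperimetry of waists and concentration of maps, *Geom. Funct. Anal.* 13 (2003), 178–215.

[GMPY] Y. Guo, M. Musso, S. Peng and S. Yan, Non-degeneracy of multi-bump solutions for the prescribed scalar curvature equations and applications, arXiv:2106.15423.

[JP] W. Ji and Y. Pu, Finitely many solutions for the prescribed scalar curvature problem at the critical flatness order, arXiv:2610.32707.

[Le] M. C. Leung, Construction of blow-up sequences for the prescribed scalar curvature equation on $S^n$. IV. Clustered blow-ups, arXiv:2107.07749.

[LWY] T. Li, J. Wei and H. Yang, Infinitely many solutions for the prescribed scalar curvature problem with volcano-like curvature; statement as quoted in [JP, Section 1].

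[Me] Y. Memarian, On Gromov's waist of the sphere theorem, *J. Topol. Anal.* 3 (2011), 7–36.

[PWW] S. Peng, C. Wang and S. Wei, Constructing solutions for the prescribed scalar curvature problem via local Pohozaev identities, *J. Differential Equations* 267 (2019), 2503–2530.

[Re] O. Rey, The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent, *J. Funct. Anal.* 89 (1990), 1–52.

[WY] J. Wei and S. Yan, Infinitely many solutions for the prescribed scalar curvature problem on $\mathbb S^N$, *J. Funct. Anal.* 258 (2010), 3048–3081; arXiv:0804.4030.

[Wh] J. H. C. Whitehead, On $C^1$-complexes, *Ann. of Math.* 41 (1940), 809–824.
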